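\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{introA}{Theorem \ref{thm:main}}
\newtheorem*{introB}{Corollary \ref{cor:type}}
\newtheorem*{introC}{Theorem \ref{thm:RP2}}
\newtheorem*{introD}{Theorem \ref{thm:hyp}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Sys}{Sys}
\DeclareMathOperator{\Red}{Red}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\PI}{PI}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
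\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\Mb}{\mathrm{Mb}}
\newcommand{\Kb}{\mathrm{Kb}}
\newcommand{\BDiff}{B\!\Diff}
\newcommand{\hq}{/\!\!/}
\newcommand{\RP}{\mathbb{R}\mathrm{P}^2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bX}{\mathbb{X}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\title{Kontsevich's finiteness conjecture holds for all $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $\BDiff_F(M)$ has the homotopy type of a finite CW complex for every compact connected $3$-manifold $M$, orientable or not, and every non-empty union $F$ of boundary components. This completes the proof of Kontsevich's conjecture, known for orientable $M$ by work of Boyd, Bregman and Steinebrunner, and proves the strengthening that they proposed. It follows that $\BDiff(M)$ has finite type for every compact $3$-manifold. To handle two-sided projective planes we show that the pseudo-isotopy group of $\RP$ is contractible, and we prove the Smale conjecture for closed hyperbolic $3$-orbifolds with isolated singularities.
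\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $M$ be a compact $3$-manifold and $F\subseteq\partial M$ a subsurface. We write $\Diff_F(M)$ for the group of diffeomorphisms that restrict to the identity on $F$, with the $C^\infty$ topology. Its classifying space $\BDiff_F(M)$ is the moduli space of $M$ relative to $F$. A space is \emph{homotopy finite} if it is weakly equivalent to a finite CW complex.

Kontsevich conjectured that $\BDiff_{\partial M}(M)$ is homotopy finite whenever $M$ is connected and has non-empty boundary \cite[Problem 3.48]{Kirby}. Boyd, Bregman and Steinebrunner proved this for orientable $M$. They also allowed part of the boundary to move, provided that this part consists of spheres and incompressible tori \cite[Theorems 6.1 and 6.2]{BBS}, and they conjectured that the proviso is unnecessary \cite[Conjecture 6.13]{BBS}. We remove both the proviso and the orientability hypothesis.

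\begin{introA}
Let $M$ be a compact connected $3$-manifold, not necessarily orientable. Let $F\subseteq\partial M$ be a non-empty disjoint union of boundary components and discs. Then $\BDiff_F(M)$ is homotopy finite.
\end{introA}

Taking $F=\partial M$ gives Kontsevich's conjecture in full, and taking $M$ orientable gives the conjecture of \cite{BBS}. One cannot allow $F=\emptyset$, as $\BDiff(S^3)\simeq B\mathrm{O}(4)$ shows. What survives in that case is \emph{finite type}, meaning that there is a CW model with finitely many cells in each dimension.

\begin{introB}
For every compact $3$-manifold $M$, the space $\BDiff(M)$ has finite type.
\end{introB}

\subsection{Overview of the proof}
We first cut $M$ along spheres, discs and two-sided projective planes. A single statement, Proposition~\ref{prop:systems}, shows that the relevant spaces of systems of surfaces are contractible. It requires the pseudo-isotopy group $\PI(S)$ of each surface $S$ to be contractible. The theorems of Hatcher and Ivanov give this for every surface but one, and we supply the missing case.

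\begin{introC}
The pseudo-isotopy group $\PI(\RP)$ is contractible.
\end{introC}

After these cuts we cone off the projective planes in the boundary. The result is an orbifold whose singular points are modelled on $\R^3/{\pm1}$, which we call a \emph{coned manifold}. We divide it into geometric pieces, using the JSJ decomposition of a doubled orientation cover, and determine the diffeomorphism group of each piece. Most pieces have a hierarchy. A closed hyperbolic one need not, and there we use Ricci flow.

\begin{introD}
If $O$ is a closed hyperbolic coned manifold, then $\Isom(O)\to\Diff(O)$ is a homotopy equivalence.
\end{introD}

It follows that the diffeomorphism group of each piece is built from finitely many compact groups, a property that we call \emph{tameness}. Compact groups act freely on frames, so fixing a frame or a boundary face gives a homotopy finite classifying space. Finally we reassemble the pieces one at a time.

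\subsection{History and previous work}
Hatcher and McCullough \cite{HM} proved Kontsevich's conjecture for irreducible orientable manifolds, with $F$ containing all compressible boundary components. Earlier, McCullough \cite{McC} had shown that the mapping class groups of orientable irreducible sufficiently large manifolds are virtually of type $F$. Nariman \cite{Nar} proved a homological version for a class of reducible manifolds, and the orientable case was settled in \cite{BBS}. The sequel \cite{BBS2} relates the moduli space of an oriented manifold to those of its prime factors. The recent survey \cite{Survey} records the conjecture as known for orientable manifolds.

We take from \cite{BBS} the use of topological posets of non-parallel spheres, the decomposition of the frame bundle, and the idea of fixing one piece after another. We also quote their theorem for closed orientable irreducible manifolds. The surgery arguments go back to Hatcher \cite{Hat95} and, for discs, to McCullough \cite{McC}. The hierarchy argument follows Waldhausen, Hatcher and Ivanov \cite{Wal,Hat76,Iva76}, and the treatment of fibred pieces is a form of the Seifert construction \cite{LR}. Looking at levels close to a one-sided surface, as we do for Theorem~\ref{thm:RP2}, is an idea of Ivanov \cite{Iva82}. For manifolds, Theorem~\ref{thm:hyp} is due to Gabai \cite{Gab}, and to Hatcher and Ivanov in the Haken case. Our proof adapts that of Bamler and Kleiner \cite{BK}, and all of its analytic content is theirs.

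\subsection{Outline}
Section~\ref{sec:back} fixes notation and states the results we quote. Section~\ref{sec:sys} studies spaces of surfaces and proves Theorem~\ref{thm:RP2}. Section~\ref{sec:geo} treats geometric pieces, and Section~\ref{sec:irr} glues them together. Section~\ref{sec:main} proves the main theorem.

\section{Background on $3$-manifolds and homotopy theory}\label{sec:back}

\subsection{3-manifolds}
Manifolds are smooth. They are compact, apart from the evident covers and open subsets. Surfaces in $3$-manifolds are properly embedded and two-sided unless stated otherwise. We write $M|S$ for $M$ cut along $S$, and $\wh M$ for $M$ with its boundary spheres capped by balls. A manifold is \emph{irreducible} if every sphere in it bounds a ball, so it may contain projective planes. The M\"obius band is $\Mb$ and the Klein bottle is $\Kb$. The group $\PI(S)$ consists of the diffeomorphisms of $S\times I$ that fix $S\times0$ pointwise and preserve $S\times1$. The words ``equivalence'' and ``contractible'' refer to weak homotopy equivalence.

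We use geometrisation and the following results.

\begin{enumerate}[(A)]
\item \emph{Surfaces} \cite{Sma,EE,Gra,Eps66}. We have $\Diff(S^2)\simeq\mathrm O(3)$ and $\Diff(\RP)\simeq\SO(3)$. Homotopic diffeomorphisms of a closed surface are isotopic. If $\chi(S)\le0$, then $\Diff_0(S)\simeq\Isom_0(S)$ for any constant curvature metric with geodesic boundary, and this is a torus whose fundamental group is the centre of $\pi_1S$. If $\partial S\ne\emptyset$, the diffeomorphisms that fix $\partial S$ and act trivially on the fundamental groupoid based in $\partial S$ form a contractible group. For $D^2$ and $\Mb$ this group is all of $\Diff_\partial(S)$.

\item \emph{Hatcher and Ivanov} \cite{Hat76,Hat83,Iva76}. The group $\Diff_\partial(D^3)$ is contractible, and so is $\PI(S)$ for connected $S\ne\RP$. If $M$ is closed, $\RP$-irreducible and sufficiently large, then $\Diff(M)$ is equivalent to the space of homotopy automorphisms of $M$.

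\item \emph{Waldhausen} \cite[Corollary 3.2, Proposition 5.4]{Wal}. Let $H\ne S^2$ be orientable. A connected $\pi_1$-injective surface in $H\times I$, not a sphere, with its boundary in $H\times1$, is parallel into $H\times1$. Two transverse homotopic closed $\pi_1$-injective surfaces of positive genus in an orientable irreducible manifold are either disjoint and parallel, or there is a \emph{pocket} between them. A pocket is an embedded $H\times I$ with $\partial H\times I$ collapsed to $\partial H\neq\emptyset$, having one side in each surface.

\item \emph{Finite group actions on an orientable $3$-manifold $Y$.} If $Y=H\times I$ with $H$ closed of positive genus, an action preserving each end is conjugate to a product action \cite[Theorem 8.1]{MS}. The same holds for a free involution of $S^2\times I$ preserving each end, and involutions of $D^3$ or $S^3$ with non-empty finite fixed set are linear \cite{Liv,DL}. If $Y$ is irreducible with empty or incompressible toral boundary, and is not a $\Sol$-manifold, its JSJ tori can be chosen invariant \cite[Theorem 8.6]{MS}. If $Y$ is closed and geometric, or has finite volume hyperbolic interior, then it has an invariant geometric structure \cite[Theorem 2.1]{MS}, \cite[Theorems E, H and 5.5]{DL}.
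\end{enumerate}

A \emph{coned manifold} is a compact $3$-orbifold $O$ whose singular points, the \emph{cone points}, are interior points modelled on $\R^3/{\pm1}$. Surfaces in $O$ lie in the complement $O^\circ$ of the cone points. Fundamental groups and covers are those of the orbifold. The orientation double cover of $O$ is a manifold $X$, possibly disconnected, with an involution $\tau$ having finitely many fixed points. We call $O$ \emph{irreducible} if $X$ is.

\begin{lem}\label{lem:cone}
\begin{enumerate}
\item If $O$ is irreducible, so is $O^\circ$.
\item Let $N$ be irreducible without boundary spheres, and let $O$ be obtained by coning off the projective planes in $\partial N$. If every two-sided projective plane in $N$ is boundary parallel, then $O$ is irreducible.
\item For $N$ and $O$ related by coning, both $\Diff(N)$ and $\Diff(O)$ are equivalent to the subgroup of diffeomorphisms that are orthogonal in fixed charts at the cone points.
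\end{enumerate}
\end{lem}
\begin{proof}
(1) A sphere in $O^\circ$ has two disjoint lifts. One of them bounds a ball not containing the other, and this ball is disjoint from its image under $\tau$.

(2) Otherwise the equivariant sphere theorem \cite{Dun} gives a sphere in $X$ that bounds no ball and is equal to or disjoint from its $\tau$-image. If it contains a fixed point, then $\tau$ exchanges its sides, and we replace it by a parallel copy. It now covers a sphere or a two-sided projective plane in $N$. In both cases the hypotheses make it bound a ball in $X$.

(3) Use uniqueness of collars and of equivariant tubular neighbourhoods, together with $\Diff(\RP)\simeq\SO(3)\simeq\GL_3(\R)/{\pm1}$.
\end{proof}

The same argument identifies $\Diff_\partial(D^3/{\pm1})$ with $\PI(\RP)$ up to equivalence.

\subsection{Fibre sequences}
We use freely the theorems of Cerf and Palais, in the form recalled in \cite[\S\S2.2--2.3]{BBS}. Restriction maps between spaces of diffeomorphisms, embeddings and submanifolds are fibre bundles, and spaces of collars and tubular neighbourhoods are contractible. So we may round corners, thicken a submanifold, or pass between fixing a submanifold and fixing its germ, without changing homotopy types. We write $\Diff(M,S)$ for the setwise stabiliser of $S$, $\Fr$ for frame bundles, and $Z\hq G$ for homotopy orbits. For the actions just mentioned, $Z\hq G$ is the disjoint union over the orbits of the classifying spaces of the stabilisers.

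\subsection{Homotopy finite spaces and tame groups}
Homotopy finite spaces are closed under homotopy pushouts and finite covers. A fibration with homotopy finite base and fibres has homotopy finite total space \cite[Lemma 2.15]{BBS}. Unordered configuration spaces of compact manifolds are homotopy finite \cite[proof of Lemma 6.3]{BBS}.

\begin{defn}
A topological group $G$ is \emph{tame} if the following holds. Whenever $Z$ is a $G$-space such that $Z\hq K$ is homotopy finite for all compact Lie subgroups $K\le G$, the space $Z\hq G$ is homotopy finite.
\end{defn}

\begin{lem}\label{lem:tame}
A group $G$ is tame in each of the following cases.
\begin{enumerate}
\item It has a tame subgroup whose inclusion is an equivalence.
\item It is a Lie group with finitely many components.
\item The group $\pi_0G$ acts cellularly, without inversions, on a contractible complex with finitely many orbits of cells, and the stabilisers of the cells in $G$ are tame.
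\end{enumerate}
\end{lem}
\begin{proof}
Case (1) is immediate, and (2) follows by taking a maximal compact subgroup. In (3), let $C$ be the complex. Then $Z\hq G\simeq(Z\times C)\hq G$ is built by finitely many homotopy pushouts from the spaces $Z\hq G_e$, with $e$ a cell.
\end{proof}

\subsection{A selection lemma}
The next lemma is the obstruction argument behind both Theorem~\ref{thm:RP2} and Theorem~\ref{thm:hyp}.

\begin{lem}\label{lem:select}
Let $(Z,Z_0)$ be a pair of finite polyhedra, $\Omega$ a space and $J$ a poset. For $j\in J$ let $U_j\subseteq Z$ be open, and let $E_j\subseteq U_j\times\Omega$ be a Serre fibration over $U_j$ with contractible fibres $E_j(z)\subseteq\Omega$. Suppose that each set $\{j: z\in U_j\}$ is non-empty and directed, and that $E_{j'}(z)\subseteq E_j(z)$ for $j\le j'$ when both are defined. Let $s\colon Z_0\to\Omega$ satisfy $s(z)\in E_j(z)$ whenever $z\in U_j$. Then $s$ extends to $Z$ so that each $s(z)$ lies in some $E_j(z)$.
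\end{lem}
\begin{proof}
Triangulate the pair so finely that each closed top-dimensional simplex $e$ lies in some $U_{j(e)}$. Each point of the codimension one skeleton lies in some $U_j$ with $j\ge j(e)$ for all closed top simplices $e$ containing it, and the same $j$ works nearby. Subdivide that skeleton accordingly, label its top simplices, and continue downwards. We obtain a cell structure with labels such that $\bar e\subseteq U_{j(e)}$, and $j(e')\ge j(e)$ whenever $e'\subseteq\bar e$. Now extend $s$ upwards over the cells. On $\partial e$ it is already a section of $E_{j(e)}$, and so it extends over $e$ as a section of $E_{j(e)}$.
\end{proof}

\section{Systems of surfaces}\label{sec:sys}

\subsection{Removing parallel surfaces}
Let $M$ be a connected $3$-manifold or coned manifold and let $A\subseteq\partial M$ be open. Let $\cX$ be a non-empty union of path components of the space of connected surfaces with boundary in $A$. A \emph{product region} is an embedded $S\times I$ with $\partial S\times I\subseteq A$ and both ends in $\cX$. Its ends are called \emph{parallel}. A \emph{system} is a non-empty finite set of disjoint members of $\cX$, and it is \emph{reduced} if no two members are parallel. Systems and reduced systems form topological posets $\Sys(\cX)\supseteq\Red(\cX)$ under inclusion. Consider these conditions.

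\begin{enumerate}[(S1)]
\item A member of $\cX$ lying between the ends of a product region cuts it into two product regions.
\item $M$ is not a cyclic chain of product regions.
\item $\PI(S)$ is contractible for all $S\in\cX$.
\item Suppose that $S_0\in\cX$ is transverse to $S_1,\dots,S_n\in\cX$ and meets one of them. Then there are $i\geq 1$ and $S_i'\in\cX$ with the following properties. The surface $S_i'$ meets $S_0$ transversally in fewer components than $S_i$ does. It is disjoint from $S_i$, and from each $S_j$ that is disjoint from $S_i$.
\end{enumerate}

\begin{prop}\label{prop:systems}
Under \textup{(S1)--(S4)} the realisation $\|\Red(\cX)\|$ is contractible. In particular, if any two disjoint members of $\cX$ are parallel, then $\cX$ is contractible.
\end{prop}
\begin{proof}
Consider the discrete simplicial complex whose simplices are the systems. Given a finite subcomplex, choose $S_0$ transverse to its vertices. Replacing $S_i$ by $S_i'$ as in (S4) is a homotopy, and finitely many replacements bring the subcomplex into the star of $S_0$. So the complex is contractible. The subcomplex of surfaces disjoint from a given system is also contractible, since a close parallel copy of a member of that system cones off any finite part. By the discretisation criterion \cite[Proposition 2.18]{BBS}, these two facts imply that $\|\Sys(\cX)\|$ is contractible.

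Undoing the barycentric subdivision, $\|\Sys(\cX)\|$ becomes the space $K$ of formal convex combinations of members of a system. The subspace $K'$ corresponding to $\|\Red(\cX)\|$ uses only reduced systems. By (S1) and (S2), parallelism divides a system into \emph{families}, each a set of levels in one copy of $S\times I$. Filter $K$ and $K'$ by the number $n$ of families. The $n$th stage of $K$ is formed by attaching
\[
\Delta^{n-1}\times_{\Sym_n}Z_n\quad\text{along}\quad\partial\Delta^{n-1}\times_{\Sym_n}Z_n,
\]
where a point of $Z_n$ is an ordered tuple of convex combinations, one for each family of a system. For $K'$ one uses the subspace $Z_n'$ where each family has a single member. It suffices to show that $Z_n'\to Z_n$ is an equivalence.

Pass to the $2^n$-sheeted covers on which each family is cooriented. This orders each family, so $Z_n$ becomes the realisation of an $n$-fold semi-simplicial space with vertex space $Z_n'$. A face map forgets one surface. It is a fibration, and its fibre is the space of surfaces parallel to a given boundary surface $S$ in one component of $M$ cut along the remaining system. The contractible space of collars of $S$ in that component is a principal $\PI(S)$-bundle over this fibre. So the fibre is contractible by (S3). A semi-simplicial space whose face maps are equivalences is equivalent to its space of vertices \cite[Theorem 2.12]{ERW}. Apply this in each of the $n$ directions.
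\end{proof}

We usually verify (S4) by \emph{innermost surgery}. Among the discs in $S_0$ bounded by a circle of some $S_0\cap S_i$, choose a disc $D$ that is minimal under inclusion. If $S_0$ is a disc and there are only arcs, choose a minimal half-disc instead. The interior of $D$ misses $S_i$, and $D$ misses each $S_j$ disjoint from $S_i$. Surger $S_i$ along $D$ and push the result off $S_i$ towards $D$. If a component of the result lies in $\cX$, it can be taken as $S_i'$.

\subsection{Discs}
The following is well known when there are no projective planes \cite{Hat76,Hat83}.

\begin{cor}\label{cor:discs}
Let $V$ be an irreducible manifold or coned manifold.
\begin{enumerate}
\item The space of discs in $V$ with a given boundary curve is empty or contractible.
\item Let $Q$ be a compact connected surface with boundary, lying in the interior of $V$ and in no ball. The space of ways to cap a given set of circles of $\partial Q$ by disjoint discs, meeting $Q$ only in those circles, is empty or contractible.
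\end{enumerate}
\end{cor}
\begin{proof}
(1) Let $A$ be an annulus around the curve, and let $\cX$ consist of the discs bounded by core circles of $A$. Two disjoint members, together with an annulus in $A$, form a sphere. The ball it bounds contains no component of $\partial V$, so the discs are parallel. This also gives (S1). Condition (S2) is clear, (S3) holds by (B), and innermost surgery gives (S4). So $\cX$ is contractible, and it fibres over the contractible space of core circles.

(2) The exterior of $Q$ is irreducible, since no ball contains $Q$. Choose the discs one at a time and apply (1).
\end{proof}

\subsection{The projective plane}

\begin{thm}\label{thm:RP2}
The pseudo-isotopy group $\PI(\RP)$ is contractible.
\end{thm}
\begin{proof}
Let $N=\RP\times I=(S^2\times I)/\tau$, and let $\cP$ be the connected space of surfaces in the interior of $N$ that are parallel to $\RP\times0$. As above, $\cP\simeq B\PI(\RP)$, so we must contract $\cP$.

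Let $z$ be the height on $S^2$ and $\theta$ the longitude. Thus $\tau(\theta,z,s)=(\theta+\pi,-z,s)$. For $0<c<1$ put
\[
W_c=\{|z|\le c\}/\tau\cong\Mb\times I,\qquad A_c=\{|z|=c\}/\tau\cong S^1\times I .
\]
The closure of $N\setminus W_c$ is a ball. Write $W=W_{1/2}$ and $A=A_{1/2}$.

Suppose that $P\in\cP$ is transverse to $A_c$. The circles of $P\cap A_c$ are two-sided in $P$, so exactly one component $Q_c(P)$ of $P$ cut along them is non-orientable. It is a projective plane with holes, and it carries $\pi_1N$. So it lies in $W_c$, and it grows with $c$. At least one of its boundary circles is essential in $A_c$. Otherwise capping them would give a map $\RP\to W_c$ that is non-trivial on $\pi_1$, whereas $\pi_1W_c=\Z$. Call $c<1/2$ \emph{good} for $P$ if $P$ is transverse to $A_c$ and exactly one circle of $\partial Q_c(P)$ is essential in $A_c$. This is an open condition on $P$.

\smallskip
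\emph{Step 1: all sufficiently small regular values $c$ are good for $P$.}
Let $\wt P\subset S^2\times I$ be the sphere covering $P$, with a $\tau$-invariant metric. Let $\gamma$ be a circle of $\wt P\cap\{z=c\}$ that is essential in the annulus $\{z=c\}$. It meets its image under the rotation $\theta\mapsto\theta+\pi$, since the two curves cut off equal areas. Hence there are points $(\theta,c,s)\in\gamma$ and $(\theta,-c,s)\in\tau\gamma$.

Along any sequence $c\to0$, a subsequence of such pairs converges to a point $q\in\wt P$ at which $\partial/\partial z$ is tangent to $\wt P$. So $q$ is a regular point of $z|_{\wt P}$. Take a gradient flow box around $q$, in which the level sets are arcs. Eventually both points of the pair lie in this box. It follows that, for all small $c$, each such $\gamma$ is joined to $\tau\gamma$ by a gradient segment $\beta$ of $z|_{\wt P}$.

The segment $\tau\beta$ also joins $\gamma$ to $\tau\gamma$. The set $\gamma\cup\beta\cup\tau\gamma\cup\tau\beta$ is connected and $\tau$-invariant, so its image in $P$ contains a one-sided loop. Gradient segments starting at different points of $\{z=c\}$ are disjoint. Two different circles $\gamma$ would therefore give disjoint one-sided loops in $P\cong\RP$, which is impossible.

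\smallskip
\emph{Step 2: the space $\cP'\subset\cP$ of surfaces meeting $A$ transversally in one circle is contractible.}
The circle is essential in $A$ by the argument above, so it ranges over the contractible space of core circles. Outside $W$ the surface is a disc in a ball. Inside $W$ it is a two-sided M\"obius band that carries $\pi_1W$. Such a band cuts $W$ into two products \cite[Theorem 10.2]{Hem}, so these bands form a space equivalent to $B\PI(\Mb)$. All three spaces are contractible.

\smallskip
\emph{Step 3: if $c$ is good for $P$, the spaces
\[
E(P,c)=\{P'\in\cP: P'\supset Q_c(P)\},\qquad E'(P,c)=E(P,c)\cap\cP'
\]
are contractible.}
For $E(P,c)$ this is Corollary~\ref{cor:discs}(2). Let $\gamma$ be the essential boundary circle of $Q=Q_c(P)$. It is non-trivial in $\pi_1W$. So in a member of $E'(P,c)$, the disc capping $\gamma$ contains the circle of intersection with $A$, and the other discs lie in $W$. Such a member is therefore given by three successive choices:
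\begin{enumerate}[(i)]
\item discs in the interior of $W$ capping the other circles of $\partial Q$, which produce a M\"obius band $B$ with $\partial B=\gamma$;
\item an annulus in $W$ from $\gamma$ to a core circle of $A$, otherwise disjoint from $B$;
\item a disc in the complementary ball.
\end{enumerate}
These choices exist. For (i), push the discs that the circles bound in $A_c$ slightly out of $W_c$, pushing outer discs further than inner ones. For (ii), take $\gamma\times[c,1/2]$. The choices (i) and (iii) are contractible by Corollary~\ref{cor:discs}.

By Step 2, $B$ is a shrunken copy of a level of $W\cong\Mb\times I$. So its exterior is $\Kb\times I$, with $\gamma\subset\Kb\times0$ separating two M\"obius bands. Any annulus from $\gamma$ to $\Kb\times1$ cuts $\Kb\times I$ into two copies of $\Mb\times I$ \cite[Theorem 10.2]{Hem}. Hence $\PI(\Kb)$ acts transitively on these annuli, with stabiliser equivalent to $\PI(\Mb)^2$, and they form a contractible space.

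This space fibres over the space of curves in $\Kb$ isotopic to $\gamma$, which is also contractible. Indeed, no isotopy reverses $\gamma$ or exchanges its sides, as one sees in $\pi_1\Kb$. So by (A) the stabiliser of $\gamma$ in $\Diff_0(\Kb)$ is equivalent to the circle of rotations, and hence to $\Diff_0(\Kb)$. The core circles of $A$ form a contractible subspace of this space of curves. Thus the choice (ii) is contractible as well.

\smallskip
\emph{Step 4.}
Let $x\mapsto P_x$ be a map from a sphere to $\cP$. Let $U_c$ be the set of $x$ for which $c$ is good for $P_x$. By Step 1 and Sard's theorem these open sets cover the sphere. Let $E_c(x)$ be the space of paths in $E(P_x,c)$ from $P_x$ to $E'(P_x,c)$. It is contractible by Step 3, and it shrinks as $c$ grows. Locally in $x$, the surface $Q_c(P_x)$ moves by ambient isotopies supported away from $A$, so these spaces form a Serre fibration over $U_c$. Lemma~\ref{lem:select} gives a homotopy of our map into $\cP'$, which is contractible by Step 2.
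\end{proof}

So (S3) always holds, and $\Diff_\partial(D^3/{\pm1})$ is contractible.

\subsection{Incompressible surfaces}\label{sub:inc}
Let $O$ be a connected irreducible coned manifold. Let $A\subseteq\partial O$ be a compact $\pi_1$-injective subsurface, possibly empty, whose components have $\chi\le0$. Let $Y$ be the double of $X$ along the preimage of $A$. It is orientable and irreducible, and $O=Y/\Lambda$, where $\Lambda=(\Z/2)^2$ is generated by $\tau$ and the reflection.

Let $S\subset O$ be a connected surface with boundary in the interior of $A$. Suppose that its preimage in $Y$ consists of closed $\pi_1$-injective surfaces of positive genus. Let $\cX(S)$ be the space of all such surfaces whose preimage has its components homotopic to components of the preimage of $S$. Here ``homotopic'' means having conjugate fundamental groups.

\begin{prop}\label{prop:inc}
If $O$ is not a cyclic chain of product regions, then $\cX(S)$ is contractible.
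\end{prop}
\begin{proof}
Write $T_i\subset Y$ for the preimage of $S_i\in\cX(S)$. The group $\Lambda$ permutes the components of $T_i$ transitively. It preserves a coorientation of $T_i$, because $S_i$ is two-sided.

Suppose that $S_0$ and $S_1$ are disjoint. By (C), some component of $T_0$ is parallel to a component of $T_1$, and all components lying between them are levels. So we find a product between $T_0$ and $T_1$ whose interior misses both. Its $\Lambda$-translates are equal or disjoint, and its stabiliser preserves both ends. By (D) it projects to a product region between $S_0$ and $S_1$. The same argument gives (S1). By Proposition~\ref{prop:systems} it remains to check (S4), which we do equivariantly in $Y$.

If some circle of some $T_0\cap T_i$ is inessential, perform innermost surgery along a $\Lambda$-orbit of discs in $T_0$ and discard the spheres. As $\pi_2Y=0$, this does not change the homotopy classes of the components, and we are done.

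So assume that all circles are essential. Let $U\subseteq T_i$ be a component that meets $T_0$, and let $V\subseteq T_0$ be a component homotopic to $U$. If $U$ meets $V$, then (C) gives a pocket. If not, $U$ and $V$ cobound a product, which $T_0$ enters through $U$. By (C) a part of $T_0$ in this product is parallel into $U$, so again there is a pocket.

Choose a pocket $R$ that is minimal under inclusion among the pockets between $T_0$ and any of the other surfaces. Say it lies between $T_0$ and $T_i$. Let $T_j$ be equal to $T_i$ or disjoint from it. A component of $T_j$ in the interior of $R$ is $\pi_1$-injective, and is not closed since $R$ is a handlebody. Its boundary lies in the $T_0$-side of $R$, so by (C) it cuts off a smaller pocket. Thus $T_j$ misses the interior of $R$, and by the symmetric argument so does $T_0$.

It follows that $R$ is the closure of a component of $Y\setminus(T_0\cup T_i)$. Since $\Lambda$ preserves both coorientations, the translates of $R$ are equal or disjoint, and they all lie on one side of $T_i$. Take the boundary, on that side, of a thin invariant regular neighbourhood of $T_i\cup\Lambda R$. It is isotopic to $T_i$, and its image in $O$ is the required $S_i'$.
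\end{proof}

\section{Geometric pieces and the Smale conjecture}\label{sec:geo}

A \emph{piece} is a connected irreducible coned manifold $P$ whose boundary is divided by disjoint circles, the \emph{edges}, into $\pi_1$-injective \emph{faces} with $\chi\le0$. Diffeomorphisms of a piece are required to permute its faces and edges. Let $\cD(P)$ be the group of diffeomorphisms of the universal cover $\wt P$ that commute with $\pi_1P$ and preserve each lifted face and edge. We first show that $\cD(P)$ is contractible in the cases we need.

\subsection{The Haken case}
Let $O$ be a connected irreducible coned manifold with $\partial O\ne\emptyset$. Let $\cK(O)$ be the group of diffeomorphisms of $\wt O$ that commute with $\pi_1O$ and fix $\partial\wt O$ pointwise. Equivalently, $\cK(O)$ is the subgroup of $\Diff_\partial(O)$ acting trivially on the fundamental groupoid based in $\partial O$.

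\begin{prop}\label{prop:K}
The group $\cK(O)$ is contractible.
\end{prop}
\begin{proof}
Consider one component of $X$. Let $h$ be the largest number of disjoint, pairwise non-parallel, closed incompressible surfaces of positive genus in it. This is finite by Haken's theorem \cite[Chapter 13]{Hem}. Let $b$ be the sum of the squares of the genera of its boundary components. We induct on $(h,b)$ lexicographically.

If $\partial X$ contains a sphere, then $O$ is $D^3$ or $D^3/{\pm1}$ by (D), and we use (B) or Theorem~\ref{thm:RP2}. Otherwise we choose a surface $S$ with $\partial S\neq\emptyset$, as follows.

If $\partial O$ is compressible, let $S$ be a compressing disc. If it is not, choose $u\in H^1(X;\Z)$ that is rationally non-zero on $\partial X$ and satisfies $\tau^*u=\epsilon u$ with $\epsilon=\pm1$. Represent $u$ by $\psi\colon X\to S^1$. Then $\varphi=\psi\cdot(\psi\tau)^\epsilon$ represents $2u$ and satisfies $\varphi\tau=\varphi^\epsilon$. A generic level of $\varphi$ avoids the fixed points and projects to a two-sided surface in $O$. Compress this surface in $O^\circ$ until it is $\pi_1$-injective. Since $u$ is non-zero on $\partial X$, some component $S$ has a lift whose boundary is not null-homologous in $\partial X$. Then no lift of $S$ is boundary parallel.

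Let $O_j$ be a component of $O|S$. Closed incompressible surfaces that are non-parallel in the orientation cover of $O_j$ remain incompressible and non-parallel in $X$, because every lift of $S$ meets $\partial X$. So $h$ does not increase. If $S$ is a disc, then $b$ decreases. In the other case, add to these surfaces a copy of a component of $\partial X$ that meets a lift of $S$. It is parallel to none of them, since otherwise that lift would lie in a collar and be boundary parallel by (C). So $h$ decreases. In both cases $\cK(O_j)$ is contractible by induction.

Next, the $\cK(O)$-orbit of $S$ is contractible. For a disc this is Corollary~\ref{cor:discs}. Otherwise let $A$ be a union of annuli around $\partial S$. The double of each lift of $S$ is $\pi_1$-injective in $Y$, because an arc in $S$ that is homotopic into $A$ is homotopic into $\partial S$. So $\cX(S)$ is defined, and it is contractible by Proposition~\ref{prop:inc}. It fibres over the contractible space of choices of a core circle in each annulus. Hence its subspace of surfaces with boundary $\partial S$ is contractible. The group $\cK(O)$ preserves this subspace, since it acts trivially on the fundamental groups of $Y$, and acts transitively on it by isotopy extension.

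Finally, the stabiliser of $S$ fibres over the group of diffeomorphisms of $S$ that fix $\partial S$ and act trivially on its fundamental groupoid. This base is contractible by (A). The fibre is equivalent to $\prod_j\cK(O_j)$.
\end{proof}

\begin{cor}\label{cor:D}
The group $\cD(P)$ is contractible if $\partial P\ne\emptyset$. It is also contractible if $P$ is closed, non-orientable, and modelled on $\bE^3$, $\bH^2\times\R$ or $\Sol$.
\end{cor}
\begin{proof}
Suppose that $\partial P\ne\emptyset$. Restrict first to one lift of each edge, and then, relative to the edges, to one lift of each face. These restrictions are fibrations over groups of equivariant diffeomorphisms of lines and of universal covers of surfaces. Those groups are contractible, by convexity and by (A). The last fibre is $\cK(P)$.

Suppose that $P$ is closed. If it has no cone points, it is $\RP$-irreducible and has $b_1>0$, so the claim follows from (B). Assume that it has a cone point, and put $\pi=\pi_1P$.

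The group $\pi$ acts isometrically on a line without a fixed point. For $\bH^2\times\R$ and $\Sol$ this line is the $\R$ factor. For $\bE^3$, the holonomy is the product of $\{\pm1\}$ with the holonomy of $X$, which is cyclic or $(\Z/2)^2$ and so preserves a direction. The action gives a non-zero class in $H^1(\pi;\R)$ with coefficients twisted by a sign. So there is also an integral class, and hence an action on a simplicial line without a fixed point. By the usual transversality construction, $\pi$ splits non-trivially along a connected $\pi_1$-injective surface $S$. Irreducibility rules out $S^2$ and $\RP$.

As $P$ has a cone point, it is not a chain of product regions. So $\cX(S)$ is contractible, and $\cD(P)$ acts transitively on it. The stabiliser acts on the tree dual to the lifts of $S$. It fixes each lift of a cone point, since by Smith theory that lift is the only fixed point of its isotropy group. So it fixes the convex hull of the corresponding vertices, which is the whole tree because the splitting is non-trivial. Thus the stabiliser preserves each lift of $S$ and each of its sides. Restriction to one lift has contractible base by (A), and its fibre is the product of the groups $\cK$ of the components of $P|S$.
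\end{proof}

\subsection{The closed hyperbolic case}
We quote the following output of Ricci flow through singularities. Bamler and Kleiner use property (3) to treat non-orientable manifolds. It is a consequence of the uniqueness of the flow.

\begin{thm}[{\cite[\S1 and \S6]{BK}}]\label{thm:BK}
Let $(X,g_X)$ be a closed orientable hyperbolic $3$-manifold. To each Riemannian metric $g$ on $X$ one can assign an open set $W_g\subseteq X$ and a metric $\check g$ on $W_g$ with these properties.
\begin{enumerate}
\item $(W_g,\check g)$ is isometric to the complement of a finite set in $(X,g_X)$.
\item If $g$ is hyperbolic, then $(W_g,\check g)=(X,g)$.
\item Every isometry of $g$ preserves $(W_g,\check g)$.
\item If $g_n\to g$, then each compact $K\subset W_g$ lies in $W_{g_n}$ for large $n$, and $\check g_n\to\check g$ smoothly on $K$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:hyp}
If $O$ is a closed hyperbolic coned manifold, then $\Isom(O)\to\Diff(O)$ is a homotopy equivalence. Equivalently, $\cD(O)$ is contractible.
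\end{thm}
\begin{proof}
The two statements are equivalent by Mostow rigidity. By \cite{Gab} we may assume that $X$ is connected. Since $\pi_1X$ has trivial centraliser in $\pi_1O$, the group $\cD=\cD(O)$ consists of the diffeomorphisms of $X$ that commute with $\tau$ and are homotopic to the identity.

Let $z\mapsto f_z$ be a map $S^{n-1}\to\cD$. Extend the family $f_z^*g_X$ to a family of $\tau$-invariant metrics $g_z$ over $D^n$. Theorem~\ref{thm:BK} gives $\tau$-invariant pairs $(W_z,\check g_z)$. Let $\overline W_z\cong(X,g_X)$ be the completion.

Call $K\subseteq X$ \emph{large} if it is $\tau$-invariant, it is the complement of the interiors of finitely many disjoint balls, and $\partial K$ contains no fixed point. A connected submanifold with spherical boundary and non-trivial fundamental group lies in no ball. In an irreducible manifold it is therefore the complement of a union of balls. This has two consequences. First, removing small round balls about the punctures exhausts $W_z$ by large sets. Second, for large $K\subset W_z$, the complement of $K$ in $\overline W_z$ is a union of balls, so $\pi_1X\cong\pi_1K\cong\pi_1\overline W_z$.

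By Mostow rigidity there is then a unique isometry $j_z\colon\overline W_z\to(X,g_X)$ whose restriction to large sets is homotopic to their inclusion in $X$. By uniqueness, $j_z$ commutes with $\tau$, and $j_z=f_z$ for $z\in S^{n-1}$. Moreover $j_z|_K$ is continuous on the open set $U_K=\{z:K\subset W_z\}$. Indeed, by (4) and the Arzel\`a--Ascoli theorem these isometric embeddings subconverge, and uniqueness identifies the limit.

For $z\in U_K$ let $E_K(z)=\{f\in\cD: f|_K=j_z|_K\}$. These spaces are fibres of a restriction map, so they form a fibration over $U_K$. The complements of $K$ and $j_z(K)$ are unions of balls. Each ball is either moved off itself by $\tau$ or, by (D), carries the action $-1$. By (A), $j_z|_K$ extends equivariantly over these balls. So $E_K(z)$ is non-empty, and it is equivalent to a product of copies of $\Diff_\partial(D^3)$ and $\Diff_\partial(D^3/{\pm1})$. It is contractible by (B) and Theorem~\ref{thm:RP2}. Lemma~\ref{lem:select}, applied to the poset of large sets, extends $f$ over $D^n$.
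\end{proof}

\subsection{Geometric models}
A piece $P$ is \emph{geometric} if it has the following form. There is a geometry $\bX\in\{\bH^3,\bE^3,\bH^2\times\R,\Sol\}$ and a discrete group $\Pi\le\Isom(\bX)$, cocompact or, for $\bH^3$, of finite covolume. The piece is $\bX/\Pi$ with its cusps truncated at a common small volume. Its faces are the mirrors and the cusp cross-sections, and they meet at right angles. If $P$ is closed, we also require it to be non-orientable. The reflections in $\Pi$ divide $\bX$ into chambers, and $\wt P$ is a truncated chamber. By the last two subsections, $\cD(P)$ is contractible.

For $\bX=\bH^2\times\R$, let $Q$ be the image of $\Pi$ in $\Isom(\bH^2)$, let $L$ be the kernel, and let $L_0\le L$ be its subgroup of translations. Then $Q$ is discrete and cocompact, and $L_0\cong\Z$ \cite[\S4]{Sco}. Put $B=\bH^2/Q$. Every automorphism of $Q$ is induced by a diffeomorphism of $\bH^2$, and the centraliser $\Diff(\bH^2)^Q=\Diff_0(B)$ is contractible \cite{EE,DE}.

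Define $\cF$ to be $\Isom(\bH^3)$, the affine group of $\bE^3$, the group $\Sol\rtimes\Aut(\Sol)$, or, for $\bH^2\times\R$, the group of all diffeomorphisms
\[
(w,t)\longmapsto(f(w),\pm t+u(w)).
\]

\begin{lem}\label{lem:rigid}
Every automorphism $\alpha$ of $\Pi$ is induced by an element of $\cF$, and the centraliser of $\Pi$ in $\cF$ is contractible. For $\bH^3$ and $\Sol$ the group $\Out(\Pi)$ is finite.
\end{lem}
\begin{proof}
For $\bH^3$ this is Mostow--Prasad rigidity. For $\bE^3$ it is Bieberbach's theorem, the centraliser being a vector space.

For $\Sol$, choose a characteristic finite index subgroup $\Gamma\le\Pi$ contained in $\Sol$. Automorphisms of the lattice $\Gamma$ extend uniquely to $\Sol$, so we may assume that $\alpha$ fixes $\Gamma$. The centraliser of $\Gamma$ in $\cF$ is the group of right translations. So $\alpha$ differs from the identity by a cocycle of the finite group $\Pi/\Gamma$ with values in $\Sol$. This is a coboundary, by averaging in $\R$ and then in $\R^2$. The centraliser of $\Pi$ is the fixed subgroup of $\Pi/\Gamma$ in $\Sol$, which is contractible because $\exp$ is a diffeomorphism. Finally, $\Out(\Gamma)$ is finite \cite[\S4.4]{BBS} and $\Gamma$ has trivial centraliser in $\Pi$, so $\Out(\Pi)$ is finite.

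For $\bH^2\times\R$, the subgroup $L$ is the largest virtually cyclic normal subgroup. So $\alpha$ induces automorphisms of $Q$ and $L_0$, which we realise by a map $(w,t)\mapsto(f(w),\pm t)$. Conjugation by this map differs from $\alpha$ by a cocycle of $\Pi/L_0$ with values in the vertical translations. The group $\Pi/L_0$ acts properly on $\bH^2$, so a partition of unity writes this cocycle as the coboundary of some $u\in C^\infty(\bH^2)$. Correcting by $(w,t)\mapsto(w,t+u(w))$ realises $\alpha$. The centraliser of $\Pi$ is $V\rtimes\Diff(\bH^2)^Q$, where $V$ is the vector space of equivariant functions $u$.
\end{proof}

Let $G(P)=N_\cF(\Pi)/\Pi$. It acts on $P$, and $\pi_0G(P)=\Out(\Pi)$ by Lemma~\ref{lem:rigid}.

\begin{prop}\label{prop:model}
The inclusion $G(P)\to\Diff(P)$ is an equivalence.
\end{prop}
\begin{proof}
Let $\wt G$ be the group of all lifts to $\wt P$ of diffeomorphisms of $P$. Diffeomorphisms preserve the set of mirrors, since in the cusped case the mirrors are the faces with $\chi<0$. So each $g\in\wt G$ extends by reflection to a homeomorphism of the truncated $\bX$ that normalises $\Pi$. This defines $\wt G\to\Aut(\Pi)$ with kernel $\cD(P)$.

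Choose $f\in\cF$ inducing the same automorphism as $g$. Then $f^{-1}g$ commutes with $\Pi$, so it preserves the wall of each reflection. It also preserves each side of that wall, because some translate of the wall lies entirely on one side. Hence $f$ preserves $\wt P$. So $\wt G$ and the stabiliser of $\wt P$ in $N_\cF(\Pi)$ have the same image in $\Aut(\Pi)$, and both kernels are contractible. Now divide by $\pi_1P$.
\end{proof}

\subsection{Tameness}
Put $\Mod(P)=\Out(Q)$ if $\bX=\bH^2\times\R$, and $\Mod(P)=\Out(\Pi)$ otherwise. Call a subgroup of $\Diff(P)$ \emph{full} if its image in $\Mod(P)$ is finite or has finite index.

\begin{prop}\label{prop:tame}
If $P$ is geometric, every full open subgroup $H\le\Diff(P)$ is tame.
\end{prop}
\begin{proof}
We first note that $\Mod(P)$ acts on a contractible complex with finite stabilisers and finitely many orbits of cells. For $\bH^3$ and $\Sol$, take a point.

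For $\bE^3$, let $\Phi\le\GL_3(\Z)$ be the holonomy. The map $\Out(\Pi)\to N(\Phi)/\Phi$ has finite kernel and an image of finite index. Take the fixed set of $\Phi$ in Soul\'e's cocompact equivariant deformation retract of the space of positive definite forms \cite{Sou}.

For $\bH^2\times\R$, choose a characteristic orientable surface subgroup of $Q$, with finite quotient $\Phi$. Then $\Out(Q)=N(\Phi)/\Phi$, with the normaliser taken in the extended mapping class group of that surface. Take the fixed set of $\Phi$ in the thick part of Teichm\"uller space. The thick part is a cocompact, semi-analytic, equivariant deformation retract \cite{JW}. The retraction follows a vector field that lengthens short geodesics, so averaging makes it equivariant for orientation reversing classes too.

By Proposition~\ref{prop:model} and Lemma~\ref{lem:tame}, we may now assume that $H$ is open in $G(P)$ and has finite image $\Theta$ in $\Mod(P)$. Except for $\bH^2\times\R$, it is then a Lie group with finitely many components, and we are done.

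In the remaining case, realise $\Theta$ as a finite subgroup of $\Diff(B)$ \cite{Ker}. Let $H'\le H$ consist of the elements covering this subgroup. Then $H/H'\cong\Diff(\bH^2)^Q$ is contractible, so it suffices to treat $H'$. Its identity component is $V/(V\cap\Pi)$. The kernel of $\Out(\Pi)\to\Out(Q)$ is virtually a quotient of $H^1(\Pi/L_0;L_0)$. So $\pi_0H'$ is finitely generated and virtually abelian, and it acts properly and cocompactly on a triangulated Euclidean space. By Lemma~\ref{lem:tame} we may assume that $\pi_0H'$ is finite.

If $V$ contains the non-zero constant functions, then $V\cap\Pi=L_0$, and the constants give a normal circle $C=\R/L_0$ in $H'$. Otherwise $V\cap\Pi$ is trivial, and we let $C$ be trivial. In both cases $H'/C$ is an extension of a finite group by a real vector space, so it splits. The preimage of a splitting is a compact Lie subgroup equivalent to $H'$.
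\end{proof}

\begin{cor}\label{cor:faces}
Let $P$ be geometric and let $E$ be a non-empty union of faces. If $H$ is a full open subgroup of $\Diff_E(P)$, then $BH$ is homotopy finite.
\end{cor}
\begin{proof}
Choose a face $E_1\subseteq E$. Let $H_1\le\Diff_{E_1}(P)$ and $H_0\le\Diff(P)$ be the unions of the components that meet $H$. Then $H_0$ is tame by Proposition~\ref{prop:tame}, and $Z=H_0/H_1$ is a connected covering space of $\Diff_0(E_1)$.

A compact Lie subgroup $K\le H_0$ preserves a metric on $P$, so it acts faithfully on $E_1$. It lies in the torus $\Isom_0(E_1)$ for some constant curvature metric with geodesic boundary. By (A), $Z\hq K$ is equivalent to a connected cover of the torus $\Isom_0(E_1)/K$, and so is homotopy finite. Hence $BH_1\simeq Z\hq H_0$ is homotopy finite.

The fibre $H_1/H$ of $BH\to BH_1$ is a connected cover of the identity component of the group of face-preserving diffeomorphisms of $E$ that fix $E_1$. Restricting to edges and then to faces shows, by (A), that this component is aspherical with finitely generated abelian fundamental group. So the fibre is equivalent to a torus.
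\end{proof}

\section{Decomposing irreducible $3$-manifolds}\label{sec:irr}

This section proves the base case of the main theorem.

\begin{thm}\label{thm:atomic}
Let $O$ be a connected irreducible coned manifold whose boundary components, if any, are $\pi_1$-injective and have $\chi\le0$.
\begin{enumerate}
\item $\BDiff_F(O)$ is homotopy finite for every non-empty union $F$ of boundary components.
\item $Z\hq\Diff(O)$ is homotopy finite when $Z$ is $\Fr(O^\circ)$, or $\Fr(\partial O)$, or the space of frames at the cone points.
\end{enumerate}
\end{thm}

A compact Lie group of diffeomorphisms preserves a metric and acts freely on orthonormal frames. So for each $Z$ in (2), its homotopy orbits are equivalent to a compact manifold with corners. The same holds for the part of $Z$ over a piece, a union of faces, or a union of edges.

\subsection{Cutting along a surface}\label{sub:cut}
The following set-up is modelled on \cite[Proposition 5.8]{BBS}. Let $M$ be a connected manifold or coned manifold, let $\nu$ be a closed tubular neighbourhood of a surface, and put $G=\Diff_F(M,\nu)$. The \emph{blocks} are the components of $\nu$ and of the closure of its complement. The \emph{inner faces} are the components of the frontier of $\nu$. Each inner face lies in two different blocks.

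Starting from any block $P_1$, order the blocks so that each later one shares an inner face with an earlier one. Let $G_0\le G$ be the stabiliser of $P_1$, and let $G_i\le G_0$ fix $P_1,\dots,P_i$ pointwise. Let $E_i$ be the union of $F\cap P_i$ and the inner faces that $P_i$ shares with earlier blocks.

The group $G_{i-1}$ preserves $P_i$. Let $H_i$ be its image in the group of diffeomorphisms of $P_i$ that fix $E_i$ and permute the inner faces. Then $H_i$ contains every such diffeomorphism that is the identity near the inner faces. By isotopy extension $H_i$ is open, and $G_{i-1}\to H_i$ is a principal $G_i$-bundle. The fibrations $BG_i\to BG_{i-1}\to BH_i$ give the following lemma.

\begin{lem}\label{lem:cut}
Suppose that $BH_i$ is homotopy finite for all $i\ge2$. If $Z$ is an $H_1$-space and $Z\hq H_1$ is homotopy finite, then so is $Z\hq G_0$. If $P_1$ contains a non-empty open subset of $F$, then $G_0=G$.\qed
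\end{lem}

\subsection{The canonical surface}
Let $O$ be as in Theorem~\ref{thm:atomic}. We first dispose of two cases. If $O$ is a closed orientable manifold, the theorem is \cite[Theorem 4.1]{BBS}. If $O$ is non-orientable with finite fundamental group, then $\pi_1O=\Z/2$ by \cite{Eps61}. So $X=S^3$, and by (D), $O$ is the suspension of $\RP$. Theorem~\ref{thm:RP2} then gives $\Diff(O)\simeq\SO(3)\times\Z/2=\Isom(O)$, which is compact, and the theorem follows. We exclude both cases from now on.

Let $A$ be the union of the boundary components with $\chi<0$, and form $Y$ and $\Lambda$ as in \S\ref{sub:inc}. Then $Y$ has empty or incompressible toral boundary. If $Y$ is a $\Sol$-manifold, put $T=\emptyset$. Otherwise let $T$ be a $\Lambda$-invariant system of JSJ tori.

The boundary of an invariant tubular neighbourhood of $T$ has an invariant coorientation. So it avoids the fixed points of $\tau$, and it is transverse to the mirrors. Its image in $O$ is thus a two-sided surface. Keep one component of this image for each $\Lambda$-orbit of components of $T$. Call the result $S=S_1\sqcup\dots\sqcup S_m$, and let $\nu$ be a tubular neighbourhood of $S$.

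\begin{lem}\label{lem:blocks}
Each block is a geometric piece, whose faces are its inner faces and the components of its intersection with $\partial O$.
\end{lem}
\begin{proof}
A block is the quotient by a finite group of a JSJ piece of $Y$, of a copy of $T^2\times I$, or of a closed $\Sol$-manifold. In the hyperbolic and $\Sol$ cases apply (D). In the Seifert case, double along the boundary if there is any. This gives a closed aspherical Seifert manifold, with a finite group action containing an orientation reversing element. So its geometry is $\bE^3$ or $\bH^2\times\R$. By (D) the action is isometric, and all the faces become mirrors.
\end{proof}

\begin{lem}\label{lem:canon}
For every union $F$ of boundary components, possibly empty, the inclusion $\Diff_F(O,\nu)\to\Diff_F(O)$ is an equivalence.
\end{lem}
\begin{proof}
We may assume that $m\geq1$. The spaces $\cX(S_j)$ are distinct, since distinct JSJ tori are not homotopic. Let $\mathcal S$ be the space of disjoint unions of one member of each $\cX(S_j)$. A diffeomorphism of $O$ induces a homeomorphism of $Y$, which permutes the homotopy classes of the JSJ tori. So $\Diff(O)$ acts on $\mathcal S$.

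We claim that $\mathcal S$ is contractible. It fibres over $\cX(S_1)$. This base is contractible by Proposition~\ref{prop:inc}, since a cyclic chain of product regions would make $Y$ a torus bundle, and then $T$ would be empty. Let $T_1$ be the preimage of $S_1$. For $j>1$, the group of a torus over $S_j$ fixes no edge of the tree dual to $T_1$. So a torus in $Y|T_1$ that is homotopic to it in $Y$ is already homotopic to it in $Y|T_1$. The fibre is therefore the analogous space for $S_2,\dots,S_m$ in $O|S_1$. We can repeat the argument there, as each component now has boundary outside $A$. This proves the claim, and hence the lemma for $F=\emptyset$.

The surface $S$ meets $\partial O$ only in components with $\chi<0$. It meets them in essential curves, because the faces of a geometric piece have $\chi\le0$. The space of multicurves in a given essential isotopy class on such a surface is contractible. So $\Diff(F,F\cap\nu)\to\Diff(F)$ is an equivalence onto a union of components. Comparing the fibres of the restriction maps to these two groups proves the lemma for general $F$.
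\end{proof}

\begin{lem}\label{lem:full}
For $G=\Diff_F(O,\nu)$ and any ordering of the blocks as in \S\ref{sub:cut}, each $H_i$ is full.
\end{lem}
\begin{proof}
Write $P=P_i$. For $\bH^3$ and $\Sol$ there is nothing to prove.

Let $P$ be flat. If $T=\emptyset$ and $F=\emptyset$, then $H_i=\Diff(P)$. Otherwise $P$ is covered by $T^2\times I$, and $H_i$ acts on the lattice of this torus through a finite group. If $T=\emptyset$, this holds because $H_i$ fixes a face. If $T\neq\emptyset$, it holds because the diffeomorphisms of $Y$ preserving $T$ have finite image in $\pi_0\Diff(T)$ \cite[Lemma 5.22]{BBS}. The action on the normal direction is by $\pm1$. So $H_i$ has finite image in $N(\Phi)/\Phi$, and hence in $\Out(\Pi)$.

Let $P$ be modelled on $\bH^2\times\R$. Its faces are horizontal or vertical, and the inner faces are vertical. Suppose that $F$ contains a horizontal face. Then $H_i$ acts trivially on a finite index subgroup of $Q$, and hence on $Q$.

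Suppose that it contains none. Let $B_0$ be obtained from $B$ by removing a neighbourhood of the singular locus and one more disc. The image of $\pi_0\Diff_\partial(B_0)$ has finite index in $\Out(Q)$. Over $B_0$, the piece $P$ is a bundle with fibre $\R/L$, a circle or an interval. As $B_0$ is equivalent to a graph, this bundle is associated to a double cover of $B_0$. A finite index subgroup of $\pi_0\Diff_\partial(B_0)$ lifts to this cover fixing its boundary. It therefore lifts to diffeomorphisms of $P$ that are the identity near all vertical faces, and these lie in $H_i$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:atomic}}
By Lemma~\ref{lem:canon} we may work with $G=\Diff_F(O,\nu)$. By Lemmas~\ref{lem:blocks} and~\ref{lem:full} and Corollary~\ref{cor:faces}, the space $BH_i$ is homotopy finite whenever $E_i\ne\emptyset$. This always holds for $i\ge2$.

For (1), let $P_1$ have a face in $F$, and apply Lemma~\ref{lem:cut} with $Z$ a point.

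For (2), take $F=\emptyset$. The space $Z$ is the equivariant homotopy pushout of its part over $\nu$ and its part over the other blocks, along its part over the inner faces. Each inner face belongs to exactly one block of $\nu$. So each of the three terms, after taking homotopy orbits, is a finite disjoint union of spaces $Z'\hq G_0$. Here $G_0$ is the stabiliser of some block $P_1$, and $Z'$ is the part of $Z$ over $P_1$ or over its inner faces. The group $H_1$ is tame by Proposition~\ref{prop:tame}. So $Z'\hq H_1$ is homotopy finite, by the remark after the theorem. Lemma~\ref{lem:cut} completes the proof.\qed

\section{Kontsevich's conjecture and consequences}\label{sec:main}

\begin{thm}\label{thm:main}
Let $M$ be a compact connected $3$-manifold, not necessarily orientable. Let $F\subseteq\partial M$ be a non-empty disjoint union of boundary components and discs. Then $\BDiff_F(M)$ is homotopy finite.
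\end{thm}

Throughout, $N=\wh M$, and $F_1\subseteq\partial N$ is the union of the closed components of $F$ with $\chi\le0$.

\subsection{Filling spheres and forgetting discs}

\begin{lem}\label{lem:fill}
The space $\BDiff_F(M)$ is homotopy finite in each of these cases.
\begin{enumerate}
\item $F_1\ne\emptyset$, and $\BDiff_{F_1}(N)$ is homotopy finite.
\item $F_1=\emptyset$, and both $\Fr(N)\hq\Diff(N)$ and $\Fr(\partial N)\hq\Diff(N)$ are homotopy finite.
\end{enumerate}
\end{lem}
\begin{proof}
By (A), fixing a boundary sphere or projective plane is equivalent to fixing one disc in it. So we may take $F$ to be the union of $F_1$ and some discs. Forgetting a disc gives a fibration of classifying spaces, whose fibre is a union of components of the frame bundle of a compact surface. So we may assume that $F$ is $F_1$ or a single disc. Capping all boundary spheres that miss $F$ gives a fibration whose fibre is an unordered configuration space, by (B). So we may cap them. What remains is $\BDiff_{F_1}(N)$, a component of $\Fr(\partial N)\hq\Diff(N)$, or, if the disc lies in a sphere, a component of $\Fr(N)\hq\Diff(N)$.
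\end{proof}

\subsection{Spheres, discs and projective planes}
The \emph{complexity} of $M$ is the triple $(k,c,r)$, ordered lexicographically, where:
\begin{itemize}
\item $k$ is the largest number of disjoint, pairwise non-parallel spheres in $N$ that bound no balls;
\item $c$ is the sum of $(2-\chi)^2$ over the components of $\partial N$ with $\chi\le0$;
\item $r=0$ if $k>0$, and otherwise $r$ is the largest number of disjoint, pairwise non-parallel, two-sided projective planes in $N$ that are not boundary parallel.
\end{itemize}
The numbers $k$ and $r$ are finite by the Kneser--Haken theorem \cite{Hem}. We consider three families $\cX$ of surfaces in $M$:
\begin{enumerate}[(a)]
\item the spheres that bound no ball in $N$;
\item if $k=0$, the discs whose boundary misses $F$ and bounds no disc in $\partial M$;
\item if $k=0$, the two-sided projective planes that are not boundary parallel in $N$.
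\end{enumerate}

\begin{lem}\label{lem:three}
Let $\cX$ be one of these families, and suppose that it is non-empty.
\begin{enumerate}
\item $\cX$ satisfies \textup{(S1)--(S4)}.
\item For any system $\Sigma$, each component of $M|\Sigma$ has smaller complexity than $M$.
\item $\Diff_F(M)$ has finitely many orbits on $\Red(\cX)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Condition (S1) follows from Alexander's theorem and, for planes, from (D). Condition (S2) holds because product regions miss $F\ne\emptyset$. Condition (S3) holds by (B) and Theorem~\ref{thm:RP2}. For (S4) use innermost surgery. In (a) and (b), if both resulting surfaces were trivial, the original would be too. In (c), the circles of intersection are two-sided in the planes and so bound discs. The surgery then yields a plane that is isotopic in $N$ to the old one, by irreducibility. Note that (S4) does not use $F\ne\emptyset$.

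(2) In (b) and (c) the capped components remain irreducible. In (b), compression decreases $c$. In (c), cutting does not increase $c$. In (a) and (c), take a family in a capped component that realises $k$ or $r$, move it off the caps, and add one member of $\Sigma$. By (S1) the enlarged family is still non-trivial and pairwise non-parallel in $N$. So $k$ or $r$ decreases.

(3) The size of a reduced system is bounded. Indeed, its members fall into boundedly many parallelism classes in $N$, a number controlled by $k$, $c$ or $r$. Each product region in $N$ between consecutive members contains a boundary sphere of $M$ or a disc of $F$. So it suffices to consider maximal reduced systems.

For a system $\Sigma$, let $N_\Sigma$ be $N|\Sigma$ with its boundary spheres capped. We consider it up to diffeomorphism relative to $F_1$, ignoring components $S^3$ and $\RP\times I$. Call $\Sigma$ \emph{complete} if $N_\Sigma$ contains no surface of the given type. Maximal reduced systems are complete.

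We claim that $N_\Sigma$ is the same for all complete $\Sigma$. This is the uniqueness of roots in the sense of \cite{HAM}, and we prove it by induction on complexity. Let $S\in\Sigma$. The other members of $\Sigma$ lie in $N_S$. Cutting along those that have become trivial only splits off ignored components, and the rest cut $N_S$ completely. By (2) and induction, $N_\Sigma$ depends only on $S$. Any two disjoint members of $\cX$ lie in a common complete system, so they give the same result. By (S4) the complex of disjoint members of $\cX$ is connected, which proves the claim.

The triple $(M,F,\Sigma)$ is rebuilt from this fixed manifold and boundedly many ignored components. One removes boundedly many balls and marks boundedly many discs in the boundary. One then glues pairs of spheres, discs or projective planes, and identifies others with the components of $F\setminus F_1$. By the disc theorem and (A), there are finitely many ways to do this up to isotopy relative to $F_1$. So there are finitely many triples up to diffeomorphism relative to $F$.
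\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We induct on complexity.

Suppose first that one of the families (a), (b), (c) is non-empty, and call it $\cX$. By Proposition~\ref{prop:systems} and Lemma~\ref{lem:three},
\[
\BDiff_F(M)\simeq\|\Red(\cX)\|\hq\Diff_F(M).
\]
We may compute the realisation using strict chains, which have bounded length and form finitely many orbits. The stabiliser of a chain has finite index in $\Diff_F(M,\Sigma)$, where $\Sigma$ is its largest system. So it suffices to show that each $\BDiff_F(M,\Sigma)$ is homotopy finite.

Apply Lemma~\ref{lem:cut} to a tubular neighbourhood $\nu$ of $\Sigma$, with $P_1$ meeting $F$. Each $E_i$ is a non-empty disjoint union of boundary components and discs of $P_i$. Each block has smaller complexity than $M$, by Lemma~\ref{lem:three}(2) and because the components of $\nu$ have complexity $(0,0,0)$. So $\BDiff_{E_i}(P_i)$ is homotopy finite by induction. Now require the remaining inner faces to be permuted. For spheres and planes, this passes to a finite cover. For discs, it passes to a fibration over $\BDiff_{E_i}(P_i)$ whose fibre is a union of components of an unordered configuration space of $\partial P_i\setminus E_i$. The group $H_i$ has finite index in the resulting group, because spheres, discs and projective planes have finite mapping class groups. So every $BH_i$ is homotopy finite, and hence so is $\BDiff_F(M,\Sigma)$.

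Suppose now that all three families are empty. Then $N$ is irreducible, its two-sided projective planes are boundary parallel, and any compressible boundary component lies in $F_1$.

If there is such a component, choose a compressing disc $D$ for it. By Corollary~\ref{cor:discs} and (A), $\Diff_{F_1}(N)\simeq\Diff_{F_1\cup D}(N)$. The latter is equivalent to a product, over the components of $N|D$, of groups fixing a non-empty union of boundary components. These components have smaller complexity. Induction and Lemma~\ref{lem:fill} finish this case.

If there is none, cone off the projective planes in $\partial N$. By Lemma~\ref{lem:cone}, the result $O$ satisfies the hypotheses of Theorem~\ref{thm:atomic}, and we may replace $\Diff(N)$ by $\Diff(O)$. Under this replacement $\Fr(N)$ corresponds to $\Fr(O^\circ)$, and the frames of a boundary projective plane correspond to the frames at its cone point. So Theorem~\ref{thm:atomic} gives the hypotheses of Lemma~\ref{lem:fill}, and the proof is complete.\qed

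\subsection{Finite type}
The deduction below is that of \cite[Corollary 6.10]{BBS}, which now applies to every manifold.

\begin{cor}\label{cor:type}
For every compact $3$-manifold $M$, the space $\BDiff(M)$ has finite type.
\end{cor}
\begin{proof}
If a fibration has non-empty fibres of finite type and its total space has finite type, then so does its base \cite[Proposition 2.5]{DDK}. Passing to a finite cover and then to factors, we may therefore assume that $M$ is connected. Choose a ball $D^3$ in its interior. The fibre of $\BDiff_{D^3}(M)\to\BDiff(M)$ is a union of components of $\Fr(M)$. The total space is homotopy finite, by Theorem~\ref{thm:main} applied to the exterior of the ball with $F=\partial D^3$.
\end{proof}

\end{document}
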